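\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\E}{{\mathbb E}}
\newcommand{\sR}{{\mathbb R}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[Quadratic regression and entropy power]{A quadratic regression problem
for three summands with application to the entropy power inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
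We solve a quadratic regression problem that compares the conditional variances
of a summand given two nested sums. We deduce that the entropy power of
arbitrary independent random vectors satisfies
$N(X+W)N(W+Y)\geq N(X)N(Y)+N(W)N(X+W+Y)$,
which Courtade proved for Gaussian $W$, and we obtain the same inequality for
free convolution.
\end{abstract}

\section{Introduction}

The entropy power inequality $N(X+W)\geq N(X)+N(W)$ was stated by Shannon
\cite{Shannon} and proved by Stam \cite{Stam}. Costa \cite{Costa} sharpened it
for a Gaussian summand. Artstein, Ball, Barthe and Naor \cite{ABBN} and Madiman
and Barron \cite{MB} extended it to overlapping sums, and Anantharam, Jog and
Nair \cite{AJN} combined it with the Brascamp--Lieb inequality. For its
equality cases and stability, see Eldan and Mikulincer \cite{EM} and the recent
papers \cite{GK,EGK}. These results bound the entropy of a sum from below. The
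basic bound from above is
$$N(X+W)N(W+Y)\geq N(W)N(X+W+Y),$$
due to Kaimanovich and Vershik \cite{KV} and Madiman \cite{Madiman}; see also
\cite{KM}. It holds for arbitrary independent summands, but it is strict for
Gaussian ones.

Courtade \cite{Courtade} supplied the missing term \emph{when $W$ is Gaussian}:
\begin{equation}\label{ptolemy}
  N(X+W)\,N(W+Y)\geq N(X)\,N(Y)+N(W)\,N(X+W+Y).
\end{equation}
This one inequality contains Costa's theorem and a reverse entropy power
inequality, see also \cite{Courtade17}. For Gaussian vectors with covariances
$x\Sigma$, $w\Sigma$, $y\Sigma$ it is an equality, namely Ptolemy's relation
$(x+w)(w+y)=xy+w(x+w+y)$ for four points on a line. Fradelizi, Madiman, Meyer
and Zvavitch \cite{FMMZ} proved its geometric counterpart for three arbitrary
convex bodies in the plane. As far as we know, it has remained open, even for
real random variables, whether \eqref{ptolemy} holds when $W$ is not Gaussian.
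We prove that it does, in every dimension and with no moment assumptions
(Theorem \ref{T2}). Courtade derived \eqref{ptolemy} from a more general
inequality with side information. We show that the latter fails for uniform $W$
(Proposition \ref{P-side}), so a different route is needed.

The route we take resembles that of Bo\.zejko and Bryc \cite{BB}. They prove a central
limit theorem by extracting a limit through compactness, showing that it obeys
a condition on the conditional variance of a summand given the sum, and then
solving this regression problem of Laha--Lukacs type \cite{LL}. We work
with a minimizer of the deficit in \eqref{ptolemy}. Minimality gives
two conditions on conditional variances, and the solution of the regression
problem (Theorem \ref{T1}) shows that they are compatible only if $X$ is nearly
constant. In that case \eqref{ptolemy} reduces to the Shannon--Stam inequality.
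As applications we obtain a triangle inequality for entropy deficits, a bound
on the decrease of Fisher information under convolution, an estimate along the
central limit theorem, and a free version of \eqref{ptolemy}.

\subsection{Entropy power and conditional expectations}
A random vector $U$ in $\sR^d$ with density $p$ has \emph{finite entropy} if
$p\log p$ is integrable. We then put
$$h(U)=-\int p\log p,\qquad N(U)=\frac{1}{2\pi e}\,e^{2h(U)/d}.$$
If $U$ has finite second moment but not finite entropy, we put $h(U)=-\infty$.
We write $\Var U=\E|U-\E U|^2$ and
$$H(\theta)=-\theta\log\theta-(1-\theta)\log(1-\theta),\qquad 0<\theta<1.$$
The letters $G,G_1,G_2$ stand for standard Gaussian vectors, independent of
each other and of the other variables.

Let $L_0^2(U)$ be the real Hilbert space of centered square-integrable
functions of $U$, with norm $\|\cdot\|$ and inner product
$\langle\cdot,\cdot\rangle$, and let $P_U=\E(\,\cdot\,|U)$. For a unit vector
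$e\in\sR^d$ we put $U_e=e\cdot(U-\E U)$. Given $X,W,Y$, we always write
$$A=X+W,\qquad B=W+Y,\qquad S=X+W+Y.$$

\subsection{Properties of entropy and of regression on sums}
We use the following standard facts.

\begin{lemma}[See Refs. \cite{DCT,KM}]\label{L-facts}
Let $U,U',U''$ be independent with finite second moments.
\begin{enumerate}
\item $h(U+U')\geq \theta h(U)+(1-\theta)h(U')+\frac d2H(\theta)$ for
$0<\theta<1$, and $h(U+U')\geq h(U)$.
\item If $h(U)$ is finite, then $h(U+U'+U'')-h(U+U')\leq h(U+U'')-h(U)$.
\item $h(U)\leq\frac d2\log(2\pi e\Var U/d)$.
\item If $U_k\to U$ in law and $\E|U_k|^2\to\E|U|^2$, then
$\limsup h(U_k)\leq h(U)$. In particular, $h(U+\sqrt t\,G)\to h(U)$ as $t\to0$.
\end{enumerate}
\end{lemma}

Part (1) is the linear form of the Shannon--Stam inequality. Part (4) is the
lower semicontinuity of relative entropy with respect to a Gaussian law.

The next lemma is an instance of Hoeffding's decomposition, which was used for
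related purposes by Dembo, Kagan and Shepp \cite{DKS} and in Ref. \cite{MB}.

\begin{lemma}\label{L-hoeffding}
Suppose $X$, the pair $(V,W)$, and $Y$ are independent, and let
$\xi\in L^2_0(S)$. Then
\begin{equation}\label{markov}
  \E(\xi|X,V,W)=P_A\xi,\qquad \E(\xi|V,W,Y)=P_B\xi,
\end{equation}
and
\begin{equation}\label{hoeffding}
  \|P_A\xi\|^2+\|P_B\xi\|^2\leq\|\xi\|^2+\|\E(\xi|V,W)\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Integrating out $Y$ turns a function of $S=A+Y$ into a function of $A$. This
gives the first identity, and the second follows in the same way. By
independence, the projections $Q_1=\E(\,\cdot\,|X,V,W)$ and
$Q_2=\E(\,\cdot\,|V,W,Y)$ commute, with product $\E(\,\cdot\,|V,W)$. Hence
$Q_1+Q_2-Q_1Q_2$ is an orthogonal projection, which gives \eqref{hoeffding}.
\end{proof}

\section{A quadratic regression problem for three summands}
In this section we show that a bound on the regressions of the middle summand
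forces a bound on the conditional variances of an outer one. The basic case is
$V=W$ and $\eps=0$. The additional freedom is needed in Section \ref{S-epi},
where $W$ is a small Gaussian perturbation of $V$.

\begin{theorem}\label{T1}
Suppose $X$, the pair $(V,W)$, and $Y$ are independent, and $X,W,Y$ have finite
second moments. Let $\eps\geq0$ be such that
\begin{equation}\label{close}
  \|\E(\xi|V,W)\|^2\leq\|P_V\xi\|^2+\eps\|\xi\|^2,\qquad \xi\in L_0^2(S).
\end{equation}
Suppose that for some $0<\theta<1$,
\begin{equation}\label{middle}
  \|P_Av\|^2+\|P_Bv\|^2-\theta\|P_Sv\|^2\leq\theta\|v\|^2,\qquad v\in L_0^2(V).
\end{equation}
Then for every unit vector $e$,
\begin{equation}\label{outer}
  \E\Var(X_e|A)\leq\theta\,\E\Var(X_e|S)+\eps\Var S_e .
\end{equation}
\end{theorem}

\begin{remark}
Let $X$, $V=W$, $Y$ be real Gaussian variables with variances $x,w,y$, and let
$\eps=0$. Then \eqref{middle} for linear $v$ and \eqref{outer} are both
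equivalent to
$$\theta\geq\frac{w(x+w+y)}{(x+w)(w+y)}.$$
\end{remark}

\begin{remark}
As in Theorem 2.1 of Ref. \cite{BB}, the regression hypothesis is converted
into a fractional linear relation, here \eqref{mobius} below. There the
relation is between two generating functions. Here it is between two operators
that need not commute.
\end{remark}

\subsection{Proof of Theorem \ref{T1}}
On $\calH=L^2_0(S)$ consider the self-adjoint operators $\ba=P_SP_A$ and
$\bb=P_SP_B$. They satisfy $0\leq\ba,\bb\leq1$ and
$$\langle\xi,\ba\xi\rangle=\|P_A\xi\|^2,\qquad
\langle\xi,\bb\xi\rangle=\|P_B\xi\|^2 .$$
By \eqref{hoeffding} and \eqref{close},
\begin{equation}\label{anova}
  \langle\xi,(\ba+\bb-1-\eps)\xi\rangle\leq\|P_V\xi\|^2,\qquad\xi\in\calH.
\end{equation}

\begin{claim}\label{C1}
Let $T$ be a bounded, boundedly invertible, self-adjoint operator on $\calH$.
If $T\geq\ba$ and $u\in L_0^2(X,V,W)$, then
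$$\|P_Au\|^2\geq\langle P_Su,T^{-1}P_Su\rangle .$$
If $T\geq\bb$ and $u\in L_0^2(V,W,Y)$, the same bound holds for $\|P_Bu\|^2$.
\end{claim}
\begin{proof}
Put $\xi=T^{-1}P_Su$ and
$q=\langle\xi,T\xi\rangle=\langle P_Su,T^{-1}P_Su\rangle$. By \eqref{markov},
$$q=\langle\xi,u\rangle=\langle P_A\xi,u\rangle=\langle P_A\xi,P_Au\rangle
\leq\langle\xi,\ba\xi\rangle^{1/2}\|P_Au\|\leq q^{1/2}\|P_Au\|.$$
The second statement is symmetric.
\end{proof}

Define
$$f(a)=\frac{(1-\theta)a}{1-\theta a},\qquad 0\leq a\leq1,$$
so that $0\leq f\leq 1$ and $1-f(a)=(1-a)/(1-\theta a)$.

\begin{claim}\label{C2}
We have
\begin{equation}\label{mobius}
  \bb+f(\ba)\leq1+\frac{\eps}{1-\theta}.
\end{equation}
\end{claim}
\begin{proof}
Let $\tau$ be the top of the spectrum of $\bb+f(\ba)-1$. We may assume that
$\tau>0$. Put $\beta(a)=\tau+1-f(a)$. Then $\beta\geq\tau$ and
$\bb\leq\beta(\ba)$. For $0<\delta<1/\theta-1$ the operator
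$$M=(\ba+\delta)^{-1}+\beta(\ba)^{-1}-\theta$$
is positive and invertible. We apply Claim \ref{C1} with $T=\ba+\delta$ and
with $T=\beta(\ba)$. Together with \eqref{middle} this gives
$$\langle P_Sv,MP_Sv\rangle\leq\theta\|v\|^2,\qquad v\in L^2_0(V).$$
Given $\xi\in\calH$, take $v=P_V\xi$. By the Cauchy--Schwarz inequality,
$$\|v\|^4=\langle\xi,P_Sv\rangle^2
\leq\langle\xi,M^{-1}\xi\rangle\langle P_Sv,MP_Sv\rangle
\leq\theta\langle\xi,M^{-1}\xi\rangle\|v\|^2 .$$
Thus $\|P_V\xi\|^2\leq\theta\langle\xi,M^{-1}\xi\rangle$. The operator $M$ is a
function of $\ba$ alone. As $\delta\to0$, $\theta M^{-1}$ converges in norm to
$g(\ba)$, where
$$g(a)=\frac{\theta a\beta}{a+\beta-\theta a\beta},\qquad\beta=\beta(a);$$
the denominator is at least $(1-\theta)\tau$. So \eqref{anova} gives
\begin{equation}\label{abg}
  \ba+\bb-1-\eps\leq g(\ba).
\end{equation}
Now $a+\beta-1-\theta a\beta=\tau(1-\theta a)$, and therefore
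$$a+\beta-1-g(a)
=\frac{(a+\beta)(a+\beta-1-\theta a\beta)}{a+\beta-\theta a\beta}
\geq(1-\theta)\tau .$$
Equivalently, $g(a)\leq a-f(a)+\theta\tau$. Inserting this into \eqref{abg} we
get $\bb+f(\ba)-1\leq\eps+\theta\tau$. Hence $\tau\leq\eps+\theta\tau$.
\end{proof}

We now test \eqref{mobius} on a linear function. Put $x=\Var X_e$,
$s=\Var S_e$ and $\eps'=\eps/(1-\theta)$. We may assume that $x>0$. Since
$P_BS_e=B_e$, we have $\langle S_e,(1-\bb)S_e\rangle=x$, so
\begin{equation}\label{test}
  \langle S_e,f(\ba)S_e\rangle\leq x+\eps's .
\end{equation}
Let
$$\Lambda=\|P_AX_e\|^2-\theta\|P_SX_e\|^2,\qquad
M_\delta=(\ba+\delta)^{-1}-\theta,$$
with $\delta$ as above. Claim \ref{C1} gives
$\langle P_SX_e,M_\delta P_SX_e\rangle\leq\Lambda$. Since
$x=\langle S_e,P_SX_e\rangle$, the Cauchy--Schwarz inequality gives
$x^2\leq\langle S_e,M_\delta^{-1}S_e\rangle\Lambda$. As $\delta\to0$ we have
$M_\delta^{-1}\to f(\ba)/(1-\theta)$ in norm, so by \eqref{test},
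$$\Lambda\geq\frac{(1-\theta)x^2}{x+\eps's}\geq(1-\theta)(x-\eps's)
=(1-\theta)x-\eps s .$$
This is \eqref{outer}, because
\begin{equation}\label{lambda}
  \E\Var(X_e|A)-\theta\,\E\Var(X_e|S)=(1-\theta)x-\Lambda .
\end{equation}
\qed

\section{Entropy power of three summands}\label{S-epi}
In this section we use Theorem \ref{T1} to prove \eqref{ptolemy}. Passing to an
extremizer of a smoothed functional is a familiar step, see Geng and Nair
\cite{GN} and Refs. \cite{Courtade,AJN}. In those papers the extremizer is
identified by a tensorization argument, which we do not use. The link between
second variations of entropy and norms of conditional expectations goes back to
Ahlswede and G\'acs \cite{AG}.

\begin{theorem}\label{T2}
Suppose that
\begin{enumerate}
\item $X,W,Y$ are independent random vectors in $\sR^d$;
\item $X$, $W$, $Y$, $X+W$, $W+Y$ and $X+W+Y$ have finite entropy.
\end{enumerate}
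Then \eqref{ptolemy} holds. Equivalently, for every $0<\theta<1$,
\begin{equation}\label{linear}
  h(A)+h(B)-\theta\bigl(h(W)+h(S)\bigr)-(1-\theta)\bigl(h(X)+h(Y)\bigr)
  \geq\frac d2H(\theta).
\end{equation}
\end{theorem}

The two forms are equivalent because
$p+q=\max_\theta e^{H(\theta)}p^\theta q^{1-\theta}$ for $p,q>0$. Assumption
(2) holds whenever $X,W,Y$ have finite entropy and finite second moments.
Gaussian vectors with proportional covariances give equality in
\eqref{ptolemy}. We do not determine all cases of equality. The Shannon--Stam
inequality is the limiting case $Y=\sqrt t\,G$, $t\to\infty$, and it is also an
ingredient of our proof.

In the three corollaries below, all random vectors have finite entropy and
finite second moments. The first concerns the deficit
$$\delta_\la(X,Y)=h\bigl(\sqrt\la X+\sqrt{1-\la}\,Y\bigr)-\la h(X)-(1-\la)h(Y).$$
It is a form of Ruzsa's triangle inequality \cite{KM} in which all terms vanish
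for Gaussian vectors with a common covariance.

\begin{corollary}\label{C-triangle}
If $X,X',Y$ are independent and $0<\la<1$, then
$$2\la(1-\la)\,\delta_{1/2}(X,X')\leq\delta_\la(X,Y)+\delta_\la(X',Y).$$
\end{corollary}

When $X'$ is a copy of $X$, this says that a lower bound for the entropy jump
$\delta_{1/2}(X,X')$ yields a lower bound for $\delta_\la(X,Y)$, whatever the
law of $Y$.

Next, let $J(U)=\int|\nabla p|^2/p$ be the Fisher information.

\begin{corollary}\label{C-fisher}
If $X,W$ are independent and $J(W)<\infty$, then
$$J(W)-J(X+W)\geq\frac{d\,N(X)}{N(W)\,N(X+W)}.$$
\end{corollary}

For $W=\sqrt t\,G$ this is a form of Costa's inequality \cite{Costa}. For
$X=\sqrt t\,G$ and $t\to\infty$ it becomes Stam's inequality $N(W)J(W)\geq d$.

Finally, let $X_1,X_2,\dots$ be independent and identically distributed, and
let $D_k$ be the relative entropy of $X_1+\dots+X_k$ with respect to the
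Gaussian law with the same mean and covariance. By Ref. \cite{ABBN}, $D_k$
decreases. We get a dimension-free lower bound for its second differences.

\begin{corollary}\label{C-clt}
For $k\geq1$,
$$D_k-2D_{k+1}+D_{k+2}\geq-\frac{2(D_1-D_{k+1})}{k(k+2)}.$$
\end{corollary}

\subsection{Proof of Theorem \ref{T2}}
Fix $\theta$, and denote the left hand side of \eqref{linear} by $F(X,W,Y)$. We
first treat a triple $(X_0,W_0,Y)$ in which $X_0,W_0$ are bounded with finite
entropy and
$$Y=Y_0+G_2,\qquad Y_0\text{ bounded}.$$
The law of $Y$ stays fixed throughout. Let $K$ be a closed ball that contains
the supports of $X_0$ and $W_0$.

Fix an integer $m\geq1$ and $\eta>0$. For probability measures $\mu,\nu$ on
$K$, let $X$ and $V$ have laws $\mu$ and $\nu$, with $X,V,G_1,Y_0,G_2$
independent. Put $W=V+G_1/\sqrt m$ and
\begin{multline*}
  \Phi(\mu,\nu)=h(A)+h(B)-\theta\bigl(h(V)+h(S)\bigr)\\
  -(1-\theta)\bigl(h(X)+h(Y)\bigr)+\eta\Var X .
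\end{multline*}

\begin{lemma}\label{L-min}
The functional $\Phi$ attains a finite minimum.
\end{lemma}
\begin{proof}
The set of pairs $(\mu,\nu)$ is weakly compact. Each of $A,B,S$ is the sum of a
fixed nondegenerate Gaussian vector and an independent vector with values in a
fixed ball. Its density is therefore pointwise continuous in $(\mu,\nu)$ and is
bounded by $Ce^{-c|z|^2}$, with $C,c>0$ independent of $(\mu,\nu)$. By
dominated convergence, $h(A)$, $h(B)$ and $h(S)$ are continuous. So is
$\Var X$. By Lemma \ref{L-facts}(3) and (4), $-h(X)$ and $-h(V)$ are bounded
below and lower semicontinuous. Finally, $\Phi$ is finite at the laws of
$X_0,W_0$.
\end{proof}

From now on $(\mu,\nu)$ is a minimizer. In particular, $h(X)$ and $h(V)$ are
finite.

\begin{lemma}\label{L-second}
Condition \eqref{middle} holds, and for every unit vector $e$,
\begin{equation}\label{strict}
  \E\Var(X_e|A)\geq\theta\,\E\Var(X_e|S)+2\eta(\Var X_e)^2 .
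\end{equation}
\end{lemma}
\begin{proof}
Let $u$ be a bounded centered function of $X$ alone or of $V$ alone. For small
$|t|$, multiply the underlying probability measure by $1+tu$. This preserves
independence and changes only $\mu$ or only $\nu$. If $U$ is one of
$X,V,A,B,S$, its density is multiplied by $1+tP_Uu$. Writing $h_t(U)$ for the
new entropy, we have
$$h_t(U)+h_{-t}(U)-2h(U)=-\E\,\psi(tP_Uu)=-t^2\|P_Uu\|^2+O(t^4),$$
where $\psi(r)=(1+r)\log(1+r)+(1-r)\log(1-r)$. The corresponding second
difference of $\Var X$ is $-2t^2|\E(uX)|^2$. By minimality, the second
difference of $\Phi$ is nonnegative.

If $u=v$ is a function of $V$, then $P_Xv=0$ and $\E(vX)=0$. Letting $t\to0$ we
get
$$-\|P_Av\|^2-\|P_Bv\|^2+\theta\|v\|^2+\theta\|P_Sv\|^2\geq0 .$$
Bounded functions are dense in $L_0^2(V)$, so \eqref{middle} follows.

If $u=X_e$, which is bounded because $K$ is, then $P_Bu=P_Vu=0$, and we get
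$$-\|P_AX_e\|^2+\theta\|P_SX_e\|^2+(1-\theta)\Var X_e
\geq2\eta|\E(X_eX)|^2\geq2\eta(\Var X_e)^2 .$$
By \eqref{lambda} this is \eqref{strict}.
\end{proof}

\begin{lemma}\label{L-copies}
Condition \eqref{close} holds with $\eps=1/m$.
\end{lemma}
\begin{proof}
Put $G^{(0)}=G_1$. We may realize $G_2$ as $(G^{(1)}+\dots+G^{(m)})/\sqrt m$,
with independent copies $G^{(j)}$ of $G_1$. Then $S$ is a symmetric function of
$G^{(0)},\dots,G^{(m)}$. For $\xi\in L_0^2(S)$ let
$$\xi_j=\E(\xi|V,G^{(j)})-P_V\xi,\qquad 0\leq j\leq m .$$
Given $V$, these variables are independent and centered, so they are
orthogonal. They have equal norms, and
$\langle\xi,\xi_j\rangle=\|\xi_j\|^2$. Bessel's inequality gives
$(m+1)\|\xi_0\|^2\leq\|\xi\|^2$. It remains to note that
$\|\E(\xi|V,W)\|^2=\|P_V\xi\|^2+\|\xi_0\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemmas \ref{L-second} and \ref{L-copies}, Theorem \ref{T1} applies to the
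minimizer. Comparing \eqref{outer} with \eqref{strict} we get
$2\eta(\Var X_e)^2\leq\Var S_e/m$. Here $\Var S_e\leq C$, with $C$ depending
only on $K$ and $Y$. Summing over an orthonormal basis,
\begin{equation}\label{small}
  \Var X\leq d\sqrt{\frac{C}{2\eta m}} .
\end{equation}

Since $h(V)\leq h(W)$, we have $\Phi(\mu,\nu)\geq F(X,W,Y)$. We regroup the
terms of $F$ as
\begin{multline*}
  F(X,W,Y)=\bigl[h(A)-\theta h(W)-(1-\theta)h(X)\bigr]\\
  +(1-\theta)\bigl[h(B)-h(Y)\bigr]-\theta\bigl[h(S)-h(B)\bigr].
\end{multline*}
By Lemma \ref{L-facts}(1), the first bracket is at least $\frac d2H(\theta)$
and the second is nonnegative. By Lemma \ref{L-facts}(2) and (3), the third is
at most
$$h(G_2+X)-h(G_2)\leq\frac d2\log\Bigl(1+\frac{\Var X}d\Bigr)\leq\frac12\Var X .$$
Let $\mu_0,\nu_0$ be the laws of $X_0,W_0$. By \eqref{small},
$$\Phi(\mu_0,\nu_0)\geq\Phi(\mu,\nu)
\geq\frac d2H(\theta)-\frac d2\sqrt{\frac{C}{2\eta m}} .$$
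As $m\to\infty$, Lemma \ref{L-facts}(4) shows that the left hand side tends to
$F(X_0,W_0,Y)+\eta\Var X_0$. Letting then $\eta\to0$ we get
$F(X_0,W_0,Y)\geq\frac d2H(\theta)$.

It remains to remove the restrictions on the three laws. The functional $F$ is
invariant under a common dilation of its arguments. So the inequality holds
with $Y=Y_0+\sqrt t\,G_2$ for every $t>0$. Letting $t\to0$ and using Lemma
\ref{L-facts}(4), we obtain \eqref{linear} for all bounded $X,W,Y$ with finite
entropy.

In the general case, condition each of $X,W,Y$ on lying in the ball of radius
$R$ about the origin. Let $U$ be one of the six vectors in assumption (2), with
density $p$, and let $U_R$ be its conditioned version. The density of $U_R$ is
$p_R/c_R$, where $p_R\uparrow p$ almost everywhere and $c_R\uparrow1$ as
$R\to\infty$. For $0\leq r\leq p$ we have $|r\log r|\leq p+|p\log p|$. By
dominated convergence, $h(U_R)$ is finite and tends to $h(U)$. So
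\eqref{linear} passes to the limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C-triangle}]
Apply \eqref{linear} with $\theta=1-\la^2$ to the triple
$(\sqrt\la X,\sqrt{1-\la}\,Y,\sqrt\la X')$. Its sum is
$S=\sqrt{2\la}\,X_++\sqrt{1-\la}\,Y$, where $X_+=(X+X')/\sqrt2$. Lemma
\ref{L-facts}(1) gives
$$h(S)\geq\frac d2\log(1+\la)+\frac{2\la}{1+\la}h(X_+)+\frac{1-\la}{1+\la}h(Y).$$
The constants cancel, and we are left with
$$h(A)+h(B)\geq\la^2\bigl(h(X)+h(X')\bigr)+2\la(1-\la)h(X_+)+2(1-\la)h(Y).$$
Now substitute $h(X_+)=\delta_{1/2}(X,X')+\frac12(h(X)+h(X'))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C-fisher}]
With $Y=\sqrt t\,G$, inequality \eqref{ptolemy} reads
$$N(A)N(W+\sqrt t\,G)\geq tN(X)+N(W)N(A+\sqrt t\,G),$$
and the two sides agree at $t=0$. By de Bruijn's identity \cite{DCT}, the right
derivative of $N(U+\sqrt t\,G)$ at $t=0$ is $N(U)J(U)/d$ when $J(U)<\infty$.
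Since $J(A)\leq J(W)<\infty$, we may compare the derivatives of the two sides.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C-clt}]
Apply \eqref{linear} with $\theta=k(k+2)/(k+1)^2$ to the triple
$(X_1,X_2+\dots+X_{k+1},X_{k+2})$. For Gaussian summands with the same
covariance, this choice of $\theta$ gives equality. Subtracting, we get
$2D_{k+1}\leq\theta(D_k+D_{k+2})+2(1-\theta)D_1$, which is the assertion.
\end{proof}

\section{Two related inequalities}
In this section we consider two directions in which one might extend Theorem
\ref{T2}. The first extension is false and the second is true.

\subsection{The case of general side information}
Let $I$ denote mutual information. The main theorem of Ref. \cite{Courtade}
states that if $W$ is Gaussian and $T$ is conditionally independent of $X$
given $A=X+W$, then
\begin{equation}\label{strong}
  N(A)\,e^{-2I(X;T)/d}\geq N(X)\,e^{-2I(A;T)/d}+N(W).
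\end{equation}
For $T=A+Y$ this is \eqref{ptolemy}. Thus Theorem \ref{T2} says that
\eqref{strong} holds for arbitrary $W$ when the side information is additive.
Some such restriction on $T$ is necessary.

\begin{proposition}\label{P-side}
Let $X$ and $W$ be independent and uniform on $[0,\frac14]$ and $[0,1]$,
respectively. Then \eqref{strong} fails for some function $T$ of $A$ that takes
finitely many values.
\end{proposition}
\begin{proof}
Since $N(W)/N(A)=e^{-2I(X;A)}$, inequality \eqref{strong} can be written as
\begin{equation}\label{strong2}
  1\geq\frac{N(X)}{N(A)}\,e^{-2(I(A;T)-I(X;T))}+e^{-2(h(X|T)-h(X|A))}.
\end{equation}
Cut each of $[0,\frac14]$ and $[1,\frac54]$ into $k$ equal cells, keep
$[\frac14,1]$ as a single cell, and let $T$ be the cell that contains $A$. The
two outer intervals have total probability $\frac14$, so
$I(A;T)\leq\log2+\frac14\log(2k)$. Hence the first term on the right of
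\eqref{strong2} is at least $ck^{-1/2}$, with $c>0$ independent of $k$.

On the middle cell the conditional law of $X$ given $A$ does not depend on $A$,
so this cell contributes nothing to $h(X|T)-h(X|A)$. On $[0,\frac14]$ the
density of $A$ is $4a$, and given $A=a$ the variable $X$ is uniform on $[0,a]$.
Given only the cell of $a$, it lies in $[0,a+\frac1{4k}]$. The interval
$[1,\frac54]$ is symmetric, so
$$h(X|T)-h(X|A)\leq2\int_0^{1/4}4a\log\Bigl(1+\frac1{4ka}\Bigr)da\leq\frac1{2k}.$$
The right hand side of \eqref{strong2} is therefore at least
$ck^{-1/2}+1-1/k$, which exceeds $1$ for large $k$.
\end{proof}

\subsection{The case of free convolution}
For a compactly supported probability measure $\mu$ on $\sR$, the free entropy
power is
$$\calN(\mu)=\exp\Bigl(\frac12+2\iint\log|s-t|\,\mu(ds)\mu(dt)\Bigr).$$
The semicircle law $\sigma_t$ of variance $t$ has $\calN(\sigma_t)=t$. Szarek
and Voiculescu \cite{SV} used matrix approximations to prove
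$\calN(\mu\boxplus\nu)\geq\calN(\mu)+\calN(\nu)$. Theorem \ref{T2} can be
transferred in a similar way.

\begin{theorem}\label{T3}
If $\mu_1,\mu_2,\mu_3$ are compactly supported and $\calN(\mu_j)>0$ for each
$j$, then
\begin{multline*}
\calN(\mu_1\boxplus\mu_2)\,\calN(\mu_2\boxplus\mu_3)\\
\geq\calN(\mu_1)\,\calN(\mu_3)
+\calN(\mu_2)\,\calN(\mu_1\boxplus\mu_2\boxplus\mu_3).
\end{multline*}
\end{theorem}

The new point is that we need a lower bound for the entropy of a sum of three
matrices. For this we use a variant of the Wasserstein continuity estimate of
Polyanskiy and Wu \cite{PW}.

\begin{lemma}\label{L-cont}
Let $U,U'$ be random vectors in $\sR^d$ with finite second moments, not
necessarily independent, and let $\E|U-U'|^2\leq\kappa^2d$ with $\kappa>0$.
Then for $r>0$,
$$h(U')\leq h(U+rG)+d\log(1+\kappa/r).$$
\end{lemma}
\begin{proof}
Put $\rho=\sqrt{\kappa r}$, $T_1=U+rG_1$ and $T_2=U'-U+\rho G_2$. Then
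\begin{align*}
h(U')\leq h(T_1+T_2)&=h(T_1,T_2)-h(T_2|T_1+T_2)\\
&\leq h(T_1)+h(T_2)-h(T_2|T_1+T_2,U,U').
\end{align*}
Here $h(T_2)\leq\frac d2\log\bigl(2\pi e(\kappa^2+\rho^2)\bigr)$, and the last
conditional entropy equals
$\frac d2\log\bigl(2\pi e\,r^2\rho^2/(r^2+\rho^2)\bigr)$. The difference of
these two quantities is $d\log(1+\kappa/r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Identify the $n\times n$ Hermitian matrices, with the norm $(\tr x^2)^{1/2}$,
with $\sR^d$ for $d=n^2$. Given $\mu$ supported in $(-R,R)$, let
$\Gamma_n(k,\gamma)$ be the set of matrices of operator norm at most $R$ whose
spectral measure has its first $k$ moments within $\gamma$ of those of $\mu$.
Voiculescu's formula \cite{Voiculescu,HP} states that
\begin{equation}\label{micro}
  \inf_{k,\gamma}\ \limsup_{n\to\infty}
  \frac{n}{2\pi e}\bigl(\vol\Gamma_n(k,\gamma)\bigr)^{2/n^2}=\calN(\mu),
\end{equation}
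and that the same holds with $\liminf$. It has two consequences.

(a) Suppose the spectral measures of random matrices $M_n$ converge in
probability to $\mu$, their operator norms are bounded by a constant with
probability tending to $1$, and $\E\tr M_n^2\leq Cn$. Then
$\limsup nN(M_n)\leq\calN(\mu)$. Indeed, for large $R$ the probability $p_n$
that $M_n\notin\Gamma_n(k,\gamma)$ tends to $0$. Conditioning on this event and
on its complement, and using Lemma \ref{L-facts}(3), we get
$$h(M_n)\leq\log2+(1-p_n)\log\vol\Gamma_n(k,\gamma)
+p_n\frac{n^2}2\log\frac{2\pi eC}{np_n},$$
and (a) follows from \eqref{micro}.

(b) If $\calN(\mu)>0$, there are unitarily invariant random matrices $M_n$ with
uniformly bounded norms, whose spectral measures converge to $\mu$, and with
$nN(M_n)\to\calN(\mu)$. It suffices to take $M_n$ uniform on
$\Gamma_n(k_n,\gamma_n)$, with $k_n\to\infty$ and $\gamma_n\to0$ slowly enough.

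Let $X_n,W_n,Y_n$ be independent matrices given by (b) for $\mu_1,\mu_2,\mu_3$.
Put $S_n=X_n+W_n+Y_n$ and $\mu=\mu_1\boxplus\mu_2\boxplus\mu_3$. By asymptotic
freeness \cite{HP}, the spectral measures of the sums converge in probability
to the corresponding free convolutions. We apply Theorem \ref{T2} to
$(X_n,W_n,Y_n)$, multiply by $n^2$, and use (a) on the left hand side. It then
remains to show that
\begin{equation}\label{lower}
  \liminf_{n\to\infty} nN(S_n)\geq\calN(\mu).
\end{equation}

We may assume that $\calN(\mu)>0$. Let $M_n$ be given by (b) for $\mu$. Both
$M_n$ and $S_n$ are unitarily invariant, so we can couple them to have the same
Haar distributed eigenvectors, with eigenvalues in increasing order. Their
spectral measures have the same limit and uniformly bounded supports, so
$\E\tr(S_n-M_n)^2=o(n)$. Fix $t>0$ and put $r=\sqrt{t/n}$. Lemma \ref{L-cont}
applies with $\kappa/r\to0$, and together with Lemma \ref{L-facts}(2) it gives
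$$(1-o(1))\,N(M_n)\leq N(S_n+rG)\leq N(S_n)\,\frac{N(Y_n+rG)}{N(Y_n)} .$$
The matrix $rG$ belongs to the Gaussian unitary ensemble, with limiting
spectral measure $\sigma_t$. So (a) applies to $Y_n+rG$, and
$$\liminf_{n\to\infty} nN(S_n)
\geq\calN(\mu)\,\frac{\calN(\mu_3)}{\calN(\mu_3\boxplus\sigma_t)} .$$
The functional $\calN$ is weakly upper semicontinuous on measures supported in
a fixed interval. Letting $t\to0$ we obtain \eqref{lower}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} R. Ahlswede and P. G\'acs, Spreading of sets in product spaces and
hypercontraction of the Markov operator, \emph{Ann. Probab.} 4 (1976),
925--939.

\bibitem{AJN} V. Anantharam, V. Jog and C. Nair, Unifying the Brascamp--Lieb
inequality and the entropy power inequality, \emph{IEEE Trans. Inform. Theory}
68 (2022), 7665--7684.

\bibitem{ABBN} S. Artstein, K. Ball, F. Barthe and A. Naor, Solution of
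Shannon's problem on the monotonicity of entropy, \emph{J. Amer. Math. Soc.} 17
(2004), 975--982.

\bibitem{BB} M. Bo\.zejko and W. Bryc, A quadratic regression problem for
two-state algebras with application to the central limit theorem, arXiv
preprint, February 2008.

\bibitem{Costa} M. H. M. Costa, A new entropy power inequality, \emph{IEEE
Trans. Inform. Theory} 31 (1985), 751--760.

\bibitem{Courtade17} T. A. Courtade, Concavity of entropy power: equivalent
formulations and generalizations, \emph{Proc. IEEE Int. Symp. Inform. Theory},
2017.

\bibitem{Courtade} T. A. Courtade, A strong entropy power inequality,
\emph{IEEE Trans. Inform. Theory} 64 (2018), 2173--2192.

\bibitem{DCT} A. Dembo, T. M. Cover and J. A. Thomas, Information theoretic
inequalities, \emph{IEEE Trans. Inform. Theory} 37 (1991), 1501--1518.

\bibitem{DKS} A. Dembo, A. Kagan and L. A. Shepp, Remarks on the maximum
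correlation coefficient, \emph{Bernoulli} 7 (2001), 343--350.

\bibitem{EM} R. Eldan and D. Mikulincer, Stability of the Shannon--Stam
inequality via the F\"ollmer process, \emph{Probab. Theory Related Fields} 177
(2020), 891--922.

\bibitem{EGK} N. El Fartass, L. Gavalakis and I. Kontoyiannis, $L^1$ stability
of the entropy power inequality in $\sR^d$ without moment assumptions,
arXiv:2611.27790.

\bibitem{FMMZ} M. Fradelizi, M. Madiman, M. Meyer and A. Zvavitch, On the
volume of the Minkowski sums of zonoids, \emph{J. Funct. Anal.} 286 (2024).

\bibitem{GK} L. Gavalakis and I. Kontoyiannis, Conditions for equality and
stability in Shannon's and Tao's entropy power inequalities, arXiv:2509.14021.

\bibitem{GN} Y. Geng and C. Nair, The capacity region of the two-receiver
Gaussian vector broadcast channel with private and common messages, \emph{IEEE
Trans. Inform. Theory} 60 (2014), 2087--2104.

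\bibitem{HP} F. Hiai and D. Petz, \emph{The Semicircle Law, Free Random
Variables and Entropy}, Amer. Math. Soc., 2000.

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, Random walks on discrete
groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983), 457--490.

\bibitem{KM} I. Kontoyiannis and M. Madiman, Sumset and inverse sumset
inequalities for differential entropy and mutual information, \emph{IEEE Trans.
Inform. Theory} 60 (2014), 4503--4514.

\bibitem{LL} R. G. Laha and E. Lukacs, On a problem connected with quadratic
regression, \emph{Biometrika} 47 (1960), 335--343.

\bibitem{Madiman} M. Madiman, On the entropy of sums, \emph{Proc. IEEE Inform.
Theory Workshop}, 2008.

\bibitem{MB} M. Madiman and A. Barron, Generalized entropy power inequalities
and monotonicity properties of information, \emph{IEEE Trans. Inform. Theory}
53 (2007), 2317--2329.

\bibitem{PW} Y. Polyanskiy and Y. Wu, Wasserstein continuity of entropy and
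outer bounds for interference channels, \emph{IEEE Trans. Inform. Theory} 62
(2016), 3992--4002.

\bibitem{Shannon} C. E. Shannon, A mathematical theory of communication,
\emph{Bell System Tech. J.} 27 (1948), 379--423, 623--656.

\bibitem{Stam} A. J. Stam, Some inequalities satisfied by the quantities of
information of Fisher and Shannon, \emph{Information and Control} 2 (1959),
101--112.

\bibitem{SV} S. J. Szarek and D. Voiculescu, Volumes of restricted Minkowski
sums and the free analogue of the entropy power inequality, \emph{Comm. Math.
Phys.} 178 (1996), 563--570.

\bibitem{Voiculescu} D. Voiculescu, The analogues of entropy and of Fisher's
information measure in free probability theory, II, \emph{Invent. Math.} 118
(1994), 411--440.

\end{thebibliography}

\end{document}
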